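\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cj}{\overline}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sb}{\mathcal{S}}

\title{A Szeg\H{o} theorem for Bergman polynomials\\ with rough weights and fractal boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a quasidisk and let $\mu$ be a sampling measure for its Bergman space, for instance a measurable weight bounded above and below. We determine the strong asymptotics outside $G$ of the polynomials orthonormal with respect to $\mu$. The boundary need not have tangents, and the weight need not have boundary values. Their place in Szeg\H{o}'s formula is taken by an effective weight, defined by an extremal problem on the blow-up of $(G,\mu)$ at scale $1/n$. It follows that on the von Koch snowflake, and on quasi-Fuchsian domains other than disks, Carleman's formula holds with an extra constant factor larger than one. For hyperbolic polynomial Julia sets that are Jordan curves, the factor is a periodic function of $\log n$.
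\end{abstract}

\section{Introduction}

Let $G$ be a bounded Jordan domain with boundary $\Gamma$ and exterior $\Omega$. Let $\Phi$ map $\Omega$ conformally onto $\Delta=\{|\zeta|>1\}\cup\{\infty\}$, with $\Phi(\infty)=\infty$ and $\Phi'(\infty)>0$, and put $\Psi=\Phi^{-1}$. We write $\sigma$ for $\pi^{-1}$ times Lebesgue measure, $d\omega$ for normalized arclength on the unit circle $\T$, and $A^2(G)$ for the space of analytic functions in $L^2(G,\sigma)$.

A finite measure $\mu$ on $G$ with infinite support has orthonormal polynomials $p_n(z)=\gamma_nz^n+\cdots$, $\gamma_n>0$. For $\mu=w\sigma$, these are the Bergman polynomials of the weight $w$. The problem of strong asymptotics is to find the behavior of
\begin{equation}\label{Pi}
\Pi_n(\zeta):=\frac{p_n(\Psi(\zeta))\Psi'(\zeta)}{\sqrt{n+1}\,\zeta^n},\qquad \zeta\in\Delta .
\end{equation}
Convergence of functions on $\Delta$ will always mean uniform convergence on $|\zeta|\ge\rho$ for every $\rho>1$. In terms of the Szeg\H{o} function
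\[
D[u](\zeta):=\exp\Big(\frac12\int_\T\frac{\zeta+\omega}{\zeta-\omega}\log u(\omega)\,d\omega\Big),
\]
the classical answer is
\begin{equation}\label{classical}
\Pi_n\to 1/D[u\circ\Psi],\qquad u=w|_\Gamma .
\end{equation}

Carleman \cite{Ca} proved \eqref{classical} for $w=1$ and analytic $\Gamma$. Korovkin \cite{Ko} introduced analytic weights, and Suetin \cite{Su} treated H\"older weights and smooth curves. Stylianopoulos \cite{St} allowed corners, and Beckermann and Stylianopoulos \cite{BS} allowed quasicircles whose Grunsky matrix has decaying columns, both for $w=1$. Simanek \cite{Si} studied measures of product type on analytic regions. Hedenmalm and Wennman \cite{HW} found full expansions for smooth weights, and H\"ubner \cite{Hu} has recently worked under finite regularity. On the unit disk $\D$, Mi\~na-D\'iaz \cite{MD} described $p_n$ in the whole plane when $w$ is the squared modulus of an analytic function times finitely many powers of moduli of Blaschke factors.

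In all these results, when one looks at scale $1/n$ near a typical boundary point, the domain resembles a half-plane and the weight does not vary along its edge. In this paper we drop both properties. Our standing assumptions are the following.
\begin{enumerate}
\item[(A)] $G$ is a quasidisk: $\Psi$ extends to a $K$-quasiconformal homeomorphism of the sphere, also denoted by $\Psi$.
\item[(B)] $\mu$ is a sampling measure: for some $M$ and all $f\in A^2(G)$,
\[
M^{-1}\int_G|f|^2d\sigma\le\int_G|f|^2d\mu\le M\int_G|f|^2d\sigma .
\]
\end{enumerate}
Condition (B) holds for every measurable weight lying between two positive constants, for the weights of \cite{MD}, and for many discrete measures; see Luecking \cite{Lu}.

Formula \eqref{classical} can be meaningless or false in this generality. Our main result, Theorem \ref{main}, replaces it by a formula that holds for every such pair $(G,\mu)$. The new boundary weight depends only on the local geometry, so ergodic theory can evaluate the formula on self-similar domains (Theorem \ref{selfsimilar}). To our knowledge, strong asymptotics of Bergman polynomials were not known for any of those fractal domains.

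Several ingredients come from earlier work. We expand in Faber polynomials and factor their Gram matrix, as in \cite{BS}. Localization of Bergman polynomial kernels at a smooth boundary is due to Lubinsky \cite{Lb}. The blow-ups below are a version of the scenery flow \cite{BFU}, and averaging over them follows McMullen's treatment of the Schwarzian derivative \cite{Mc}. The step that links these ideas to a single polynomial $p_n$ is Proposition \ref{discrete}, a Szeg\H{o} theorem for matrices that are only approximately Toeplitz.

\section{Statement of results}

If $g$ is conformal, define $g_*\mu$ by $\int F\,d(g_*\mu)=\int (F\circ g)|g'|^2d\mu$. Thus $g_*(w\sigma)=(w\circ g^{-1})\sigma$, and (B) is conformally invariant.

Let $\Hh=\{\operatorname{Re}\xi>0\}$ and let $m$ be a M\"obius map of $\Hh$ onto $\Delta$. There is a unique M\"obius map $\Lambda$ such that $\psi=\Lambda\circ\Psi\circ m$ fixes $0$, $1$ and $\infty$. We call
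\[
x(m):=(\psi|_{\Hh},\Lambda_*\mu)
\]
a \emph{scenery} of $(G,\mu)$. For a pair $x=(\psi,\mu_x)$, the measure lives on $G_x:=\C\setminus\cj{\psi(\Hh)}$. We say that $x_j\to x$ if $\psi_j\to\psi$ locally uniformly in $\Hh$ and $\int F\,d\mu_{x_j}\to\int F\,d\mu_x$ for all $F\in C_c(G_x)$. Of special interest are
\[
m_{\tau,\omega}(\xi):=\omega\,\frac{2\tau+\xi}{2\tau-\xi},\qquad x_{\tau,\omega}:=x(m_{\tau,\omega}),\qquad \tau\ge1,\ \omega\in\T .
\]
The scenery $x_{\tau,\omega}$ magnifies $(G,\mu)$ about $\Psi(\omega)$ until an arc of harmonic measure about $1/\tau$ has unit size.

The formula $H_\phi(\xi)=\int_0^\infty\sqrt t\,e^{-t\xi}\cj{\phi(t)}\,dt$ defines an antiunitary map of $L^2(0,\infty)$ onto $A^2(\Hh)$. Put
\begin{equation}\label{defQ}
\F_x\phi(z):=\int_\Hh\frac{\cj{H_\phi(\xi)}\,\psi'(\xi)}{(\psi(\xi)-z)^2}\,d\sigma(\xi),\qquad
\Q_x(\phi):=\int_{G_x}|\F_x\phi|^2d\mu_x .
\end{equation}
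The functions $\F_x\phi$ with $\phi$ supported in $(0,1)$ play the part of the polynomials of degree less than $n$. For $L\ge1$, let $y_L$ be the unit vector of $L^2(0,1)$ that is a positive multiple of $e^{Lt}$. The \emph{effective weight} of $x$ is
\begin{equation}\label{defW}
W_L(x):=\min\{\Q_x(\phi):\ \phi\in L^2(0,1),\ \langle\phi,y_L\rangle=1\}.
\end{equation}
If $\psi(\xi)=\xi$, then $\F_x\phi(z)=\int\sqrt t\,e^{tz}\phi(t)\,dt$. Hence
\begin{equation}\label{flat}
W_L(x)=u\quad\text{if }\psi(\xi)=\xi\text{ and }\mu_x=u\sigma\text{ with }u\text{ constant}.
\end{equation}

\begin{theorem}\label{main}
Assume \emph{(A)} and \emph{(B)}, and let $W_{n,L}(\omega):=W_L(x_{n,\omega})$. There is $\kappa=\kappa(K,M)>0$ such that for all $\rho>1$ and $L\ge1$,
\[
\limsup_{n\to\infty}\ \sup_{|\zeta|\ge\rho}\big|\Pi_n(\zeta)\,D[W_{n,L}](\zeta)-1\big|\le C(K,M,\rho)\,L^{-\kappa}.
\]
In particular, if $L_n\to\infty$ slowly enough, then uniformly on closed subsets of $\Omega$,
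\[
p_n(z)=\frac{\sqrt{n+1}\,\Phi'(z)\Phi(z)^n}{D[W_{n,L_n}](\Phi(z))}\,(1+o(1)).
\]
\end{theorem}

The next theorem says that the effective weight is local.

\begin{theorem}\label{local}
Let $(x_j)$ be sceneries of pairs satisfying \emph{(A)} and \emph{(B)} with the same $K$ and $M$. Then $W_L(x_j)$ lies between two positive constants depending only on $K$ and $M$, and $(x_j)$ has a convergent subsequence. If $x_j\to x$, then $W_L(x_j)\to W_L(x)$.
\end{theorem}

The classical formula is the case in which almost all blow-ups are trivial.

\begin{corollary}\label{bv}
Assume \emph{(A)} and \emph{(B)}, with $\Gamma$ rectifiable and $\mu=w\sigma$. Suppose that for almost every $z\in\Gamma$ there is a number $u(z)$ with $\int_{G\cap B(z,r)}|w-u(z)|\,d\sigma=o(r^2)$ as $r\to0$. Then $\Pi_n\to1/D[u\circ\Psi]$.
\end{corollary}

We turn to the opposite situation. A \emph{copy} of a closed arc $J\subset\Gamma$ is an arc $g(J)$, where $g(z)=az+b$ satisfies $g(G\cap U)=G\cap g(U)$ for some neighborhood $U$ of $J$.

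\begin{definition}\label{snow}
A quasidisk is a \emph{snowflake} if $\Gamma$ contains no line segment and there are finitely many closed arcs $J_i\subset\Gamma$, the \emph{models}, with two properties. First, $\Gamma$ is a finite union of copies of models. Second, each $J_i$ is a finite union of copies of models, with $|a|<1$ and with disjoint interiors, among which every model occurs.
\end{definition}

\begin{theorem}\label{selfsimilar}
Assume \emph{(A)} and \emph{(B)}.
\begin{enumerate}
\item[i)] If $G$ is a snowflake and $\mu=\sigma$, there is a constant $c>1$ such that
\begin{equation}\label{constant}
p_n(z)=c\,\sqrt{n+1}\,\Phi'(z)\Phi(z)^n(1+o(1))
\end{equation}
uniformly on closed subsets of $\Omega$.
\item[ii)] Suppose that $G$ and $\mu$ are invariant under a discrete group $\mathcal K$ of M\"obius maps, and that $\Omega/\mathcal K$ has finite hyperbolic area. Then \eqref{constant} holds for some $c>0$. If $\mu=\sigma$ and $G$ is not a disk, then $c>1$.
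\item[iii)] Let $f$ be a monic polynomial of degree $d\ge2$ whose critical points all lie in the immediate basin $G$ of an attracting fixed point. Let $\mu=w\sigma$, with $w\circ f=w$ near $\Gamma$. Then \eqref{constant} holds with $c$ replaced by $c(\log n)$, where $c(t)$ is positive, continuous and $(\log d)$-periodic.
\end{enumerate}
\end{theorem}

On the disk, (B) can be relaxed to a logarithmic condition. We say that a weight $w$ on $\D$ is in the \emph{Szeg\H{o} class} if
\begin{equation}\label{szego}
\lim_{R\to\infty}\ \sup_{n\ge1}\int_{\{w\notin[1/R,R]\}}\big(w+|\log w|\big)\,n|z|^{2n-2}d\sigma=0 .
\end{equation}
For $w(r\omega)=u(\omega)$, this says exactly that $u$ and $\log u$ are integrable. A superscript on $\Pi_n$ will indicate the weight.

\begin{theorem}\label{szegoclass}
Let $w$ be in the Szeg\H{o} class. For $0<\delta\le1$ there are $R_\delta\ge1/\delta$ such that the weights $w_\delta=\min(w,R_\delta)+\delta$ satisfy
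\begin{equation}\label{cesaro}
\lim_{\delta\to0}\ \sup_{n\ge1}\frac1n\sum_{k<n}\ \sup_{|\zeta|\ge\rho}\big|\Pi^w_k-\Pi_k^{w_\delta}\big|^2=0,\qquad\rho>1 .
\end{equation}
If $\lim_n\Pi_n^{w_\delta}$ exists for each $\delta$, then $\lim_n\Pi_n^w$ exists and equals $\lim_{\delta\to0}\lim_n\Pi_n^{w_\delta}$.
\end{theorem}

These theorems concern the exterior of $G$ only. They give no rate of convergence in $n$, and we have no closed form for the constant $c$.

\section{Examples}

\subsection{Weights on the disk}

For $G=\D$ and $\mu=w\sigma$, the scenery $x(m)$ consists of the identity map and the weight $w\circ m$ on the left half-plane. The weights of \cite{MD} have boundary values $|v|^2$, and Corollary \ref{bv} recovers the leading term $1/\cj{v(1/\cj\zeta)}$ found there.

Let $b$ be positive, continuous, $2\pi$-periodic and nonconstant, and consider
\[
w_1(re^{i\theta})=b(\theta),\qquad w_2(re^{i\theta})=b\big(\lceil(1-r)^{-2}\rceil\theta\big).
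\]
These weights have the same distribution on every circle $|z|=r$. By Corollary \ref{bv}, $n/\gamma_n^2$ tends to the geometric mean of $b$ for $w_1$. For $w_2$, the sceneries converge to a constant weight equal to the arithmetic mean of $b$, so this is the limit of $n/\gamma_n^2$. Hence, unlike on the circle, the distribution of the weight does not determine the leading coefficients.

Next, let $w$ be invariant under a cocompact Fuchsian group $\mathcal K$, with $w$ and $\log w$ integrable over a fundamental domain. An example with infinitely many zeros is $w=|f|^2(1-|z|^2)^k$, where $f$ is a nonzero automorphic form of weight $k>0$. By subharmonicity,
\[
\sum_{g\in\mathcal K}n|g(z)|^{2n-2}|g'(z)|^2\le C
\]
on a compact fundamental domain, so \eqref{szego} holds. Theorems \ref{selfsimilar} and \ref{szegoclass} give $p_n(z)\sim c\sqrt n\,z^n$ for $|z|>1$.

\subsection{The von Koch snowflake}

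This domain is a quasidisk. Consecutive pieces of a given generation meet with a turn of $60^\circ$ (type $a$) or of $-120^\circ$ (type $b$). Label each piece by the types of its two ends. A piece labeled $(x,y)$ splits into pieces labeled $(x,a)$, $(a,b)$, $(b,a)$, $(a,y)$.

Pieces with the same label are copies of each other, because the similarity between them also matches their neighbors. Take as models three pieces of the second generation, labeled $(a,a)$, $(a,b)$ and $(b,a)$. Definition \ref{snow} is then satisfied, and \eqref{constant} holds with $c>1$.

As an application, consider the partition function $Z_n(G)=\prod_{k<n}\pi\gamma_k^{-2}$ of the Coulomb gas confined to a domain $G$ of capacity one. Johansson and Viklund \cite{JV} showed that $\log(Z_n(G)/Z_n(\D))$ is bounded for Weil--Petersson curves and of order $\log n$ for curves with corners. For a snowflake it equals $-2n\log c+o(n)$.

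\subsection{Quadratic Julia sets}

Let $f(z)=z^2+\epsilon$, $|\epsilon|<1/4$, and $w=1$. We show that $c(t)$ is not constant when $\epsilon\ne0$ is small. From $\Psi(\zeta^2)=\Psi(\zeta)^2+\epsilon$ we get
\[
\Psi(\zeta)=\zeta-\epsilon\sum_{k\ge1}2^{-k}\zeta^{1-2^k}+O(\epsilon^2).
\]
The normalized Grunsky matrix $\mathsf B$ is analytic in $\epsilon$ and has norm at most one. Therefore $\mathsf B=\epsilon\mathsf B'+O(\epsilon^2)$ in norm, where $|\mathsf B'_{ij}|=\sqrt{ij}/(i+j)$ if $i+j$ is a power of two, and $\mathsf B'_{ij}=0$ otherwise.

The Gram matrix $A$ of Section \ref{faber} is $I-\mathsf B^*\mathsf B$ by \cite[Lemma 2.1]{BS}. With $A_n$ its $n$th section,
\[
\Pi_{n-1}(\infty)^2=\langle A_n^{-1}e_n,e_n\rangle=1+|\epsilon|^2\sum_{2^k>n}\frac{n(2^k-n)}{4^k}+O(|\epsilon|^3).
\]
Summing the series gives
\[
c(\log x)^2=1+|\epsilon|^2\Big(2x-\frac43x^2\Big)+O(|\epsilon|^3),\qquad \tfrac12\le x\le1 .
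\]

\section{The Faber operator}\label{faber}

In Sections \ref{faber}--\ref{proofmain}, the letter $C$ stands for constants that depend only on $K$, $M$ and, where it occurs, $\rho$. The norm of $L^2(\mu)$ is $\|\cdot\|_\mu$.

For $z\in G$, let $\delta(z)=\operatorname{dist}(z,\partial G)$ and $B_z=B(z,\delta(z)/4)$. Apply (B) to the derivative of a Riemann map of $G$ that vanishes at $z$. By Koebe's theorem, $\mu(B(z,\delta(z)/2))\le C\delta(z)^2$. Fubini's theorem then gives, for $F\ge0$ and $E\subset G$,
\begin{equation}\label{carleson}
\int_E\Big(\frac1{\sigma(B_z)}\int_{B_z}F\,d\sigma\Big)d\mu(z)\le C\int_{\bigcup_{z\in E}B_z}F\,d\sigma .
\end{equation}
The same argument applies to any scenery.

Put $\varrho(z)=1-|\Psi^{-1}(z)|$ for $z\in G$. Quasiconformal maps send sets of bounded hyperbolic diameter to sets of bounded hyperbolic diameter. Hence
\begin{equation}\label{whitney}
C^{-1}\le\frac{\varrho(\eta)}{\varrho(z)}\le C,\qquad|\Psi^{-1}(\eta)-\Psi^{-1}(z)|\le C\varrho(z),\qquad\eta\in B_z .
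\end{equation}

The Faber polynomials are characterized by $F_k(\Psi(\zeta))=\zeta^k+O(1/\zeta)$. For a finitely supported sequence $a=(a_k)_{k\ge1}$, set
\[
\F a:=\sum_ka_kF_k'/\sqrt k,\qquad\langle Aa,b\rangle:=\int_G\F a\,\cj{\F b}\,d\mu .
\]
Let $(e_k)$ be the standard basis of $\ell^2$, and let $Ne_k=ke_k$ and $Ze_k=e_{k+1}$.

\begin{lemma}\label{faberlemma}
We have $C^{-1}\le A\le C$. There is $s_0=s_0(K)\in(0,1/4]$ such that
\begin{equation}\label{weighted}
\|\varrho^s\F a\|_\mu\le C\|N^{-s}a\|,\qquad|s|\le s_0,
\end{equation}
and, for $0<s\le s_0$ and $j\ge1$,
\begin{equation}\label{shift}
\big|\,\|\F Z^ja\|_\mu-\|\F a\|_\mu\big|\le C_s\,j^s\|N^{-s}a\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu=\cj\partial\Psi/\partial\Psi$. It vanishes off $\D$, and $\|\nu\|_\infty\le(K-1)/(K+1)$. Let $\Sb$ be the Beurling transform, which is unitary on $L^2(\C)$; see \cite{AIM}. Put
\[
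u(\zeta)=\sum a_k\zeta^k/\sqrt k,\qquad U=\sum a_k(F_k\circ\Psi)/\sqrt k,\qquad g=\partial U=(\F a\circ\Psi)\,\partial\Psi .
\]
Then $\cj\partial U=\nu g$ and $U-u=O(1/\zeta)$. So $U-u$ is the Cauchy transform of $\nu g$, and
\begin{equation}\label{beltrami}
g=u'+\Sb(\nu g).
\end{equation}
Write $\|h\|_s$ for the norm of $(1-|\zeta|)^sh$ in $L^2(\D,\sigma)$. Since $\|u'\|_0=\|a\|$, equation \eqref{beltrami} gives $\|g\|_0\asymp\|a\|$. The Jacobian of $\Psi$ is $(1-|\nu|^2)|\partial\Psi|^2$, so
\[
\int_G\varrho^{2s}|\F a|^2d\sigma\asymp\|g\|_s^2 .
\]
Taking $s=0$ and using (B) proves the first claim.

The functions $|1-|\zeta||^{\pm1/2}$ are Muckenhoupt $A_2$ weights, so $\Sb$ is bounded for $\|\cdot\|_{\pm1/4}$. By Stein--Weiss interpolation, its norm for $\|\cdot\|_s$ is at most $C^{|s|}$. Hence $h\mapsto\Sb(\nu h)$ is a uniformly strict contraction for $|s|\le s_0$, if $s_0$ is small. It follows that
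\begin{equation}\label{gs}
\|g\|_s\le C\|u'\|_s\le C\|N^{-s}a\| .
\end{equation}
The sub-mean value property, \eqref{carleson} and \eqref{whitney} turn this into \eqref{weighted}.

To prove \eqref{shift}, let $\tilde a$ be the sequence that corresponds to $\zeta^ju'$ in place of $u'$, and let $\tilde g$ be the associated function. Thus $\tilde a_{k+j}=\sqrt{k/(k+j)}\,a_k$, and
\begin{equation}\label{tildea}
\|\tilde a-Z^ja\|\le j^s\|N^{-s}a\| .
\end{equation}
By \eqref{beltrami}, on $\D$ we have
\[
(I-\Sb\nu)(\tilde g-\zeta^jg)=\Sb(\zeta^j\nu g)-\zeta^j\Sb(\nu g).
\]
The kernel of this commutator is bounded by
\[
\frac{|\zeta^j-\eta^j|}{|\zeta-\eta|^2}\le2j^s|\zeta-\eta|^{s-2}.
\]
For $0<s<\beta<1$, summation over dyadic annuli centered at $\zeta$ gives
\[
\int_\D|\zeta-\eta|^{s-2}(1-|\eta|)^{-\beta}d\sigma(\eta)\le C_{s,\beta}(1-|\zeta|)^{s-\beta}.
\]
Use this with $\beta=1/2$ and $\beta=s+1/2$. Schur's test, with test function $(1-|\zeta|)^{-1/2}$, shows that the kernel $|\zeta-\eta|^{s-2}(1-|\eta|)^{-s}$ is bounded on $L^2(\D)$. Therefore $\|\tilde g-\zeta^jg\|_0\le C_sj^s\|g\|_s$.

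Put $f=\F a$, $\tilde f=\F\tilde a$ and $b=(\Psi^{-1})^j$. In view of \eqref{gs}, we have shown that
\[
\int_G|\tilde f-bf|^2d\sigma\le C_sj^{2s}\|N^{-s}a\|^2 .
\]
For fixed $z$, the function $\tilde f-b(z)f$ is analytic, and $|b-b(z)|\le C(j\varrho)^s$ on $B_z$ by \eqref{whitney}. Hence
\[
|\tilde f(z)-b(z)f(z)|^2\le\frac C{\sigma(B_z)}\int_{B_z}\big(|\tilde f-bf|^2+(j\varrho)^{2s}|f|^2\big)d\sigma .
\]
By \eqref{carleson}, $\|\tilde f-bf\|_\mu\le C_sj^s\|N^{-s}a\|$. Finally, $0\le1-|b|\le(j\varrho)^s$, so \eqref{shift} follows from \eqref{weighted} and \eqref{tildea}.
\end{proof}

\section{Preliminary results}

\subsection{Slow variation in the degree}

Let $A_n$ be the compression of $A$ to $\C^n=\operatorname{span}(e_1,\dots,e_n)$. Let $v_n$ minimize $\langle Av,v\rangle$ among the $v\in\C^n$ with last coordinate $1$, and let $\lambda_n$ be the minimum. Then
\[
C^{-1}\le\lambda_n\le\langle Ae_n,e_n\rangle\le C,\qquad v_n=\lambda_nA_n^{-1}e_n .
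\]
With $q_n=\lambda_n^{-1/2}v_n$, we have $p_{n-1}=\F q_n$. Define
\[
\pi_n(\zeta):=\sum_{k=1}^n(q_n)_k\,\zeta^{k-n}.
\]
Apply \eqref{beltrami} with $a=q_n$. For $|\zeta|\ge\rho$, the term $\Sb(\nu g)$ is bounded, and $u'=\sqrt n\,\zeta^{n-1}(\pi_n+O(1/n))$. Thus
\begin{equation}\label{Pipi}
\Pi_{n-1}(\zeta)=\pi_n(\zeta)+O(1/n),\qquad|\zeta|\ge\rho,\qquad\Pi_{n-1}(\infty)=\lambda_n^{-1/2}.
\end{equation}

\begin{lemma}\label{slow}
There is $s=s(K,M)\in(0,s_0]$ such that
\[
\|\pi_n-\pi_{n-j}\|^2_{L^2(\T)}=\|q_n-Z^jq_{n-j}\|^2\le C(j/n)^s,\qquad0\le j<n .
\]
\end{lemma}

\begin{proof}
We first show that $v_n$ has little mass at indices much smaller than $n$, by the argument of Combes and Thomas \cite{CT}. By \eqref{weighted},
\[
|\langle Aa,b\rangle|\le C\|N^{-s}a\|\,\|N^sb\|,\qquad |s|\le s_0 .
\]
So the entire matrix function $s\mapsto N^{-s}A_nN^s$ is bounded by $C$ for complex $|s|\le s_0$. By Schwarz's lemma, it differs from $A_n$ by at most $C|s|$. We can therefore fix $s>0$ such that $\|N^{-s}A_n^{-1}N^s\|\le C$ for all $n$. This gives
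\begin{equation}\label{highfreq}
\|N^{-s}v_n\|\le Cn^{-s}.
\end{equation}

We may assume that $1\le j<n/2$. The vector $Z^jv_{n-j}$ competes in the definition of $\lambda_n$. By \eqref{shift} and \eqref{highfreq},
\begin{equation}\label{up}
\lambda_n^{1/2}\le\|\F Z^jv_{n-j}\|_\mu\le\lambda_{n-j}^{1/2}+C(j/n)^s .
\end{equation}
Conversely, replace the first $2j$ coordinates of $v_n$ by zeros, and write the result as $Z^jv$. Then $v$ competes in the definition of $\lambda_{n-j}$. By \eqref{highfreq}, $\|v_n-Z^jv\|\le C(j/n)^s$ and $\|N^{-s}v\|\le Cn^{-s}$. So \eqref{shift} gives
\begin{equation}\label{down}
\lambda_{n-j}^{1/2}\le\|\F v\|_\mu\le\lambda_n^{1/2}+C(j/n)^s .
\end{equation}
The polynomial $\F v_n$ is orthogonal to $\F(Z^jv_{n-j}-v_n)$, which has lower degree. Hence
\[
\|\F(Z^jv_{n-j}-v_n)\|_\mu^2=\|\F Z^jv_{n-j}\|_\mu^2-\lambda_n\le C(j/n)^s .
\]
Together with \eqref{up} and \eqref{down}, this proves the lemma.
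\end{proof}

\subsection{A Szeg\H{o} theorem at finite degree}

Let $r=e^{L/n}$, and let $c_1,\dots,c_n$ be positive, proportional to $r,\dots,r^n$, with $\sum c_k^2=1$. For $\omega\in\T$, let $y_\omega=(c_k\cj\omega^k)_{k=1}^n$ and
\begin{equation}\label{defV}
V_n(\omega):=\min\{\langle Aa,a\rangle:\ a\in\C^n,\ \langle a,y_\omega\rangle=1\}=\langle A_n^{-1}y_\omega,y_\omega\rangle^{-1}.
\end{equation}

\begin{proposition}\label{discrete}
For all $n\ge1$ and $L\ge1$,
\[
\int_\T\big|\pi_n(r\omega)\,D[V_n](\omega)-1\big|^2d\omega\le CL^{-s/2}.
\]
\end{proposition}

\begin{proof}
Let $R$ be the upper triangular matrix with columns $q_1,\dots,q_n$. Its diagonal is positive and $RR^*=A_n^{-1}$, so $\|R^{\pm1}\|\le C$. Define
\[
\alpha(\omega)=\langle Ry_\omega,y_\omega\rangle,\qquad\beta(\omega)=\langle R^{-1}y_\omega,y_\omega\rangle,\qquad E(\omega)=\|R^*y_\omega-\cj{\alpha(\omega)}\,y_\omega\| .
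\]
By triangularity, $\alpha$ and $\beta$ are polynomials in $1/\omega$ with positive constant terms. They are bounded by $C$ on $\T$.

The $k$th coordinate of $R^*y_\omega$ is $\cj{\pi_k(r\omega)}\,(y_\omega)_k$. Hence $\alpha(\omega)=\sum c_k^2\pi_k(r\omega)$, and
\[
E(\omega)^2+|\alpha(\omega)-\pi_n(r\omega)|^2=\sum_kc_k^2\,|\pi_k(r\omega)-\pi_n(r\omega)|^2 .
\]
We have $\sum c_k^2(n-k)\le1/(r^2-1)\le n/(2L)$. So Lemma \ref{slow} and H\"older's inequality give
\begin{equation}\label{Esmall}
\int_\T\big(E^2+|\alpha-\pi_n(r\,\cdot)|^2\big)d\omega\le CL^{-s}.
\end{equation}
Thus $y_\omega$ is nearly an eigenvector of $R^*$ for most $\omega$.

It remains to compare $\alpha$ with the outer function $1/D$, where $D=D[V_n]$. Note that $C^{-1}\le|D|\le C$. On $\T$ we have
\[
|D|^{-2}=\|R^*y_\omega\|^2=|\alpha|^2+E^2,\qquad1=\langle R^{-1}y_\omega,R^*y_\omega\rangle=\alpha\beta+O(E).
\]
Consequently, on $\T$,
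\[
|\alpha D|\le1,\qquad|\beta/D|\le|\beta|(|\alpha|+E)\le1+CE .
\]
Put $\epsilon=\int E\,d\omega\le CL^{-s/2}$. Taking means over $\T$, we find
\[
(\alpha\beta)(\infty)\ge1-C\epsilon,\qquad0<(\beta/D)(\infty)\le1+C\epsilon .
\]
So $(\alpha D)(\infty)\ge1-C\epsilon$. Since $|\alpha D|\le1$,
\[
\int_\T|\alpha D-1|^2d\omega\le2-2(\alpha D)(\infty)\le C\epsilon .
\]
The proposition follows from this and \eqref{Esmall}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local}}\label{proofmain}

The functions $h_k=\sqrt k\,\zeta^{-k-1}$ form an orthonormal basis of $A^2(\Delta)$, and
\[
\frac{\Psi'(\zeta)}{(\Psi(\zeta)-z)^2}=\sum_{k\ge1}F_k'(z)\zeta^{-k-1},\qquad z\in G .
\]
Therefore
\[
\F a(z)=\int_\Delta\frac{\cj{h(\zeta)}\,\Psi'(\zeta)}{(\Psi(\zeta)-z)^2}\,d\sigma(\zeta),\qquad h=\sum\cj{a_k}\,h_k .
\]
Given $m$, define a unitary map $U_m:\ell^2\to L^2(0,\infty)$ by $H_{U_ma}=(h\circ m)\,m'$. The kernel $dz\,d\eta/(z-\eta)^2$ is M\"obius invariant. So a change of variables gives $\F a=\Lambda'\cdot(\F_{x(m)}U_ma)\circ\Lambda$, and
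\begin{equation}\label{unitary}
\Q_{x(m)}(U_ma)=\langle Aa,a\rangle .
\end{equation}
In particular, $C^{-1}\|\phi\|^2\le\Q_x(\phi)\le C\|\phi\|^2$ for every scenery $x$. This proves the bounds in Theorem \ref{local}.

The $K$-quasiconformal maps fixing $0,1,\infty$ form a compact family \cite{AIM}. The measures $\mu_x$ satisfy the uniform local bound stated before \eqref{carleson}. Hence every sequence of sceneries has a convergent subsequence. If $x_j\to x$, then $\partial G_x$ has zero area, and every compact subset of $G_x$ or of $\psi(\Hh)$ eventually lies in $G_{x_j}$ or in $\psi_j(\Hh)$, respectively.

\begin{lemma}\label{gamma}
Let $x_j\to x$ as in Theorem \ref{local}.
\begin{enumerate}
\item[a)] If $\phi_j\to\phi$ weakly, then $\liminf\Q_{x_j}(\phi_j)\ge\Q_x(\phi)$.
\item[b)] If $\phi_j\to\phi$ in norm, then $\Q_{x_j}(\phi_j)\to\Q_x(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
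Let $k_j$ be the complex conjugate of $(H_{\phi_j}\circ\psi_j^{-1})(\psi_j^{-1})'$ on $\psi_j(\Hh)$, and zero elsewhere. Define $k$ in the same way from $\phi$ and $\psi$. Then $\|k_j\|_{L^2(\C,\sigma)}=\|\phi_j\|$, and $f_j:=\F_{x_j}\phi_j$ equals $-\Sb k_j$ on $G_{x_j}$.

If $\phi_j\to\phi$ weakly, then $k_j\to k$ almost everywhere, and hence weakly in $L^2$. So $f_j\to f:=\F_x\phi$ locally uniformly in $G_x$. Thus
\[
\int\chi|f_j|^2d\mu_{x_j}\to\int\chi|f|^2d\mu_x,\qquad\chi\in C_c(G_x),
\]
which proves a).

In case b), the norms of the $k_j$ converge as well, so $\Sb k_j\to\Sb k$ in $L^2(\C)$. Let $E_0\subset G_x$ be compact. Choose $\chi\in C_c(G_x)$, $0\le\chi\le1$, equal to $1$ on the union of the disks $B(\eta,\frac12\operatorname{dist}(\eta,\partial G_x))$, $\eta\in E_0$. For large $j$, if $z\in G_{x_j}$ and $\chi(z)<1$, then the disk $B_z$ formed in $G_{x_j}$ misses $E_0$. By \eqref{carleson},
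\[
\limsup_{j\to\infty}\int(1-\chi)|f_j|^2d\mu_{x_j}\le C\int_{G_x\setminus E_0}|\Sb k|^2d\sigma .
\]
The right side tends to zero as $E_0$ exhausts $G_x$.
\end{proof}

Suppose now that $Y_j$ are closed subspaces of $L^2(0,\infty)$ whose orthogonal projections converge strongly to the projection onto $L^2(0,1)$. Suppose also that $y^{(j)}\to y_L$ in norm and $x_j\to x$. Then
\begin{equation}\label{minima}
\min\{\Q_{x_j}(\phi):\ \phi\in Y_j,\ \langle\phi,y^{(j)}\rangle=1\}\to W_L(x).
\end{equation}
Indeed, project the minimizer for $W_L(x)$ onto $Y_j$ and normalize it. By b), the upper limit of the minima is at most $W_L(x)$. The minimizers on the left are then bounded, and their weak limit points are admissible in \eqref{defW}. So a) gives the reverse inequality. The choice $Y_j=L^2(0,1)$, $y^{(j)}=y_L$ completes the proof of Theorem \ref{local}.

For $m=m_{n,\omega}$ we compute
\[
(h_k\circ m)\,m'=\omega^{-k}\,\frac{4n\sqrt k}{(2n+\xi)^2}\Big(\frac{2n-\xi}{2n+\xi}\Big)^{k-1}.
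\]
So $U_ma=U_n\big((\omega^ka_k)_k\big)$, where $U_n$ is the operator for $\omega=1$. By \eqref{unitary}, $V_n(\omega)$ is the minimum in \eqref{minima} for the scenery $x_{n,\omega}$, the space $U_n\C^n$ and the vector $U_n\big((c_k)_k\big)$.

Let $\phi$ be piecewise continuous with bounded support, and let $a_k=n^{-1/2}\phi(k/n)$. Then $H_{U_na}\to H_\phi$ pointwise, by convergence of Riemann sums, and $\|a\|\to\|\phi\|$. Therefore $U_na\to\phi$ in norm. Applying this to functions supported in $(0,1]$ and in $(1,\infty)$ shows that the projections onto $U_n\C^n$ converge as required. It also shows that $U_n\big((c_k)_k\big)\to y_L$.

By compactness, \eqref{minima} and Theorem \ref{local}, we conclude that for fixed $L$,
\[
\sup_{\omega\in\T}|V_n(\omega)-W_{n,L}(\omega)|\to0 .
\]
Hence $D[V_n](\zeta/r)/D[W_{n,L}](\zeta)\to1$. By Proposition \ref{discrete},
\[
|\pi_n(\zeta)D[V_n](\zeta/r)-1|\le CL^{-s/4}
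\]
for $|\zeta|\ge\rho$ and large $n$. Finally, $\Pi_n-\pi_n\to0$ by \eqref{Pipi} and Lemma \ref{slow}. This proves Theorem \ref{main}, with $\kappa=s/4$. \qed

\medskip
We record a simpler normalization. As $\tau\to\infty$, the limits of $x_{\tau,\omega}$ do not change if $\Lambda$ is replaced by the \emph{affine}{} map that sends $\Psi(m_{\tau,\omega}(0))$ to $0$ and $\Psi(m_{\tau,\omega}(1))$ to $1$. Indeed, the resulting quasiconformal maps fix $0$ and $1$ and send $2\tau$ to $\infty$. The two normalizations thus differ by M\"obius maps that tend to the identity.

\begin{proof}[Proof of Corollary \ref{bv}]
At almost every $\omega$, the derivative $\Psi'$ has a finite, nonzero nontangential limit, and the hypothesis on $w$ holds at $\Psi(\omega)$. In the affine normalization, $x_{n,\omega}$ then converges to the identity map with the measure $u(\Psi(\omega))\sigma$. By \eqref{flat} and Theorem \ref{local}, $W_{n,L}\to u\circ\Psi$ boundedly almost everywhere, for every $L$. Now apply Theorem \ref{main}.
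\end{proof}

\section{Proof of Theorem \ref{selfsimilar}}

Fix $L$ and put $F(\omega,t)=\log W_L(x_{e^t,\omega})$. If $\ell_j$ are automorphisms of $\Hh$ that tend to the identity, then $x(m_j)$ and $x(m_j\circ\ell_j)$ have the same limits along any subsequence. By Theorem \ref{local}, $\log W_L(x(m))$ is therefore bounded, and uniformly continuous with respect to composition on the right. In particular, $F$ is bounded, continuous, and uniformly continuous in $t$.

For \eqref{constant}, it suffices to prove that for each $L$,
\begin{equation}\label{weak}
F(\cdot,t)\to\theta_L\quad\text{weak-$*$ in $L^\infty(\T)$, with $\theta_L$ constant.}
\end{equation}
Indeed, Theorem \ref{main} then gives $\limsup_n\sup_{|\zeta|\ge\rho}|\Pi_n-e^{-\theta_L/2}|\le CL^{-\kappa}$. So $c=\lim_Le^{-\theta_L/2}$ exists, and $\Pi_n\to c$.

\begin{lemma}\label{invariance}
Fix $\delta>0$. Let $g$ be univalent in $B=B(\Psi(\omega),\delta)$, with $g(G\cap B)=G\cap g(B)$ and $g_*(\mu|_B)=\mu|_{g(B)}$. Then $\hat g=\Phi\circ g\circ\Psi$ extends univalently to a disk about $\omega$ whose radius does not depend on $g$ or $\omega$. Moreover, uniformly in $g$ and $\omega$,
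\[
F\big(\hat g(\omega),\,t-\log|\hat g'(\omega)|\big)=F(\omega,t)+o(1),\qquad t\to\infty .
\]
\end{lemma}

\begin{proof}
The extension is given by reflection in $\T$. It omits $0$, so $|\hat g'(\omega)|$ is bounded.

Take any sequence of $g$, $\omega$ and $\tau=e^t\to\infty$. Put $\omega'=\hat g(\omega)$ and $\tau'=\tau/|\hat g'(\omega)|$. We may assume that both $x_{\tau,\omega}$ and $x_{\tau',\omega'}$ converge. By Koebe's theorem,
\[
m_{\tau',\omega'}^{-1}\circ\hat g\circ m_{\tau,\omega}\to\mathrm{id}
\]
locally uniformly. Let $\Lambda$ and $\Lambda'$ be the two affine normalizations. The map $\Lambda'\circ g\circ\Lambda^{-1}$ is univalent on disks about $0$ that exhaust $\C$. It fixes $0$, and its value at $1$ tends to $1$. So it also tends to the identity. Near any bounded set, this map carries the first rescaled measure to the second. The two limit sceneries therefore coincide, and Theorem \ref{local} applies.
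\end{proof}

\subsection{Groups}

The group $\hat{\mathcal K}=\Phi\mathcal K\Psi$ is a lattice in $\operatorname{Aut}(\Delta)$, and $x(\hat g\circ m)=x(m)$ for $\hat g\in\hat{\mathcal K}$. So $\log W_L(x(m))$ is a bounded, uniformly continuous function on the unit tangent bundle of $\Delta/\hat{\mathcal K}$.

Since $m_{\tau,\omega}(\xi)=\omega\,m_{1,1}(\xi/\tau)$, the curve $\omega\mapsto m_{\tau,\omega}$ is a circle of tangent vectors pushed by the geodesic flow for time $\log\tau$. Every arc of this circle equidistributes with respect to Liouville measure as $\tau\to\infty$. This is the standard consequence of mixing, obtained by thickening the arc in the directions that the flow does not expand \cite{EM}. It gives \eqref{weak}, with $\theta_L$ the Liouville mean of $\log W_L$.

\subsection{Julia sets}

Here $\Phi\circ f=\Phi^d$. The polynomial $f$ is hyperbolic. So for small $\delta$, all inverse branches of all iterates of $f$ are univalent on disks of radius $\delta$ centered on $\Gamma$, and their images stay near $\Gamma$. By Lemma \ref{invariance},
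\[
F(\omega,t+k\log d)=F(\omega^{d^k},t)+o(1),\qquad t\to\infty,
\]
uniformly in $\omega$ and $k\ge0$.

Integrating in $\omega$ shows that $\int F(\omega,t)\,d\omega=\theta_L(t)+o(1)$, with $\theta_L$ continuous and $(\log d)$-periodic. For $0<|j|<d^k$, the $j$th Fourier coefficient of $F(\omega^{d^k},t)$ vanishes. So $F(\cdot,t)-\theta_L(t)\to0$ weak-$*$, and
\[
\limsup_{n\to\infty}\sup_{|\zeta|\ge\rho}\big|\Pi_n-e^{-\theta_L(\log n)/2}\big|\le CL^{-\kappa}.
\]
Every tail of the sequence $(\log n)$ is dense modulo $\log d$. Hence $e^{-\theta_L/2}$ converges uniformly as $L\to\infty$, and its limit is the function $c(t)$.

\subsection{Snowflakes}

Let $I_i=\Phi(J_i)$, and let $\mathcal G$ consist of all admissible compositions of the contractions in Definition \ref{snow}, including the identity on each model. Lemma \ref{invariance} applies to all $g\in\mathcal G$ with one value of $\delta$.

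The inverses of the first-generation maps $\hat g$ define a Markov map $T$ on the disjoint union of the $I_i$. It is coded by an irreducible, aperiodic subshift of finite type. Since $\Phi$ is H\"older continuous, the arcs $\hat g(I_i)$ shrink exponentially with the generation, and by Koebe's theorem so does $|\hat g'|$. Thus $r=\log|T'|$ is H\"older continuous on the subshift, and its sums $r_k=\sum_{i<k}r\circ T^i$ tend to infinity at a uniform linear rate.

\begin{lemma}\label{nonlattice}
The function $r$ is not cohomologous to a function with values in a discrete subgroup of $\R$.
\end{lemma}

\begin{proof}
Suppose it is. Then $e^{i\alpha r}=(P\circ T)/P$ for some $\alpha\ne0$ and some continuous unimodular function $P$ on the subshift. Choose $g_1,g_2\in\mathcal G$ that map $J_1$ onto subarcs of $J_1$ with disjoint interiors. Let $t_1,t_2$ be the maps $\hat g_1,\hat g_2$ written in the angular coordinate on $I_1$. Then
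\[
P(y)=t_i'(y)^{-i\alpha}P(t_iy),\qquad i=1,2 .
\]

Let $\chi$ be the Koenigs function of $t_1$. It is analytic near $I_1$, has $\chi'>0$ on $I_1$, and makes $\ell_1=\chi t_1\chi^{-1}$ linear. Iterating the relation for $t_1$ gives $P=\mathrm{const}\cdot(\chi')^{-i\alpha}$. The relation for $t_2$ then says that $\big((\chi\circ t_2)'/\chi'\big)^{i\alpha}=1$. By continuity the quotient is constant, so $\ell_2=\chi t_2\chi^{-1}$ is affine.

Let $\Xi(\xi)=\Psi(\exp(i\chi^{-1}(\xi)))$. This function is analytic on a thin rectangle $Y$ with base $\chi(I_1)$. The contractions $\ell_i$ map $Y$ into itself, and $g_i\circ\Xi=\Xi\circ\ell_i$.

The maps $\ell_1^k\ell_1\ell_2$ and $\ell_1^k\ell_2\ell_1$ have equal slopes and different images. So they differ by a constant $b_k\neq0$, and $b_k\to0$. The corresponding similarities also have equal derivatives. Differentiating the relation between them and $\Xi$, we obtain $\Xi'(\xi+b_k)=\Xi'(\xi)$ on an open set, and hence on the whole rectangle $Y\cap(Y-b_k)$. Letting $k\to\infty$ gives $\Xi''=0$. Then $J_1$ is a segment, a contradiction.
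\end{proof}

We now use Lalley's renewal theorem \cite[Theorem 1]{La}. The transfer operator of $-r$ preserves Lebesgue measure. For a nonlattice H\"older function $r$ as above, the theorem gives a positive bounded function $h$ such that, for H\"older $\varphi\ge0$ with $\int\varphi>0$ and uniformly in $y$,
\[
\sum_{g\in\mathcal G:\ -\log|\hat g'(y)|\le t}\varphi(\hat gy)\sim e^t\,h(y)\int\varphi\,d\omega,\qquad t\to\infty .
\]
It follows that for $\eta\in C_c(\R)$,
\begin{equation}\label{renewal}
\sum_{g\in\mathcal G}\varphi(\hat gy)\,|\hat g'(y)|\,\eta\big(t+\log|\hat g'(y)|\big)\to h(y)\int\varphi\,d\omega\int_\R\eta .
\end{equation}
The left side is uniformly bounded when $\eta$ is bounded and supported in a fixed interval.

Fix a large $t_0$. Let $\vartheta$ be continuous and increasing, equal to $0$ on $(-\infty,t_0]$ and to $1$ on $[t_0+1,\infty)$. The function $b(y,t)=\vartheta(t)-\vartheta(t-r(y))$ vanishes unless $|t-t_0|\le C$. For $t>t_0+1$ we have the telescoping identity
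\[
\sum_{k\ge0}b\big(T^k\omega,t-r_k(\omega)\big)=1,
\]
in which the number of nonzero terms is bounded. By Lemma \ref{invariance},
\[
\Big|F(\omega,t)-\sum_{k\ge0}(bF)\big(T^k\omega,t-r_k(\omega)\big)\Big|\le\epsilon(t_0),
\]
where $\epsilon(t_0)\to0$ as $t_0\to\infty$. Multiply by $\varphi(\omega)$, integrate, and substitute $\omega=\hat gy$. By \eqref{renewal} with $\eta=(bF)(y,\cdot)$ and dominated convergence,
\[
\limsup_{t\to\infty}\Big|\int F(\omega,t)\varphi\,d\omega-\theta(t_0)\int\varphi\,d\omega\Big|\le\epsilon(t_0)\int\varphi\,d\omega ,
\]
where $\theta(t_0)=\iint h(y)(bF)(y,t)\,dt\,dy$ does not depend on $\varphi$. Letting $t_0\to\infty$ proves \eqref{weak} on the arcs $I_i$, with a common constant.

If $g(J_i)$ is any copy, Lemma \ref{invariance} gives $F(\hat gy,t)=F(y,t+\log|\hat g'(y)|)+o(1)$. Divide $I_i$ into short arcs and use the uniform continuity of $F$ in $t$. This gives \eqref{weak} on $\hat g(I_i)$, and hence on all of $\T$.

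\subsection{The inequality $c>1$}

Let $\mu=\sigma$, and let $\phi_0$ be the unit vector with $H_{\phi_0}(\xi)=2/(1+\xi)^2$. This is the normalized Bergman kernel of $\Hh$ at $1$. Therefore
\[
\Q_x(\phi_0)=4|\psi'(1)|^2\int_{G_x}|z-1|^{-4}d\sigma .
\]
Apply the area theorem after the inversion $z\mapsto1/(z-1)$. It shows that $\Q_x(\phi_0)\le1$, with equality only if $G_x$ is a half-plane.

By \eqref{unitary}, $\Q_{x_{\tau,\omega}}(\phi_0)=\langle Aa,a\rangle$, where $a$ represents the normalized kernel of $\Delta$ at $m_{\tau,\omega}(1)$. Averaging over $\omega$ removes the off-diagonal terms. What remains is an average of the numbers $\langle Ae_k,e_k\rangle\ge\lambda_k$, with weights that escape to infinity as $\tau\to\infty$. Since $\lambda_k\to c^{-2}$ by \eqref{Pipi},
\begin{equation}\label{cbound}
c^{-2}\le\liminf_{\tau\to\infty}\int_\T\Q_{x_{\tau,\omega}}(\phi_0)\,d\omega .
\end{equation}

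In case ii), if $G$ is not a disk, then $m\mapsto\Q_{x(m)}(\phi_0)$ is everywhere less than $1$. By equidistribution, the right side of \eqref{cbound} is its Liouville mean, which is less than $1$.

In case i), every small disk centered on $\Gamma$ contains a copy of a model whose diameter is comparable to the radius. So the boundary of every limit of $x_{\tau,\omega}$, $\tau\to\infty$, contains an arc similar to a model, and it is not a line. By compactness and Lemma \ref{gamma}, the right side of \eqref{cbound} is again less than $1$. \qed

\section{Proof of Theorem \ref{szegoclass}}

We consider weights $u$ with $\min(w,1)\le u\le w+1$. Constants now depend only on $w$ and $\rho$. Let $P_n^u$ be the monic orthogonal polynomial, and put $\ell_n(u)=(n+1)\|P_n^u\|_u^2$. Then $\Pi_n^u=\ell_n(u)^{-1/2}P_n^u/\zeta^n$.

Let $Q$ be a polynomial of degree at most $n$, and let $|\zeta|\ge\rho$ and $0<r<1$. Subharmonicity in $|z|>r$ and Jensen's inequality give
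\[
\log\Big|\frac{Q(\zeta)}{\zeta^n}\Big|^2\le\log\Big(Cr^{-2n}\int_\T(|Q|^2u)(r\omega)\,d\omega\Big)+C\int_\T\log^-u(r\omega)\,d\omega .
\]
Average with respect to $2(n+1)r^{2n+1}dr$. By \eqref{szego} and Jensen's inequality,
\begin{equation}\label{point}
|Q(\zeta)/\zeta^n|^2\le C(n+1)\|Q\|_u^2 .
\end{equation}
This and comparison with $z^n$ give $C^{-1}\le\ell_n(u)\le C$. If $u\le u'$, then
\[
\|P_n^{u'}-P_n^u\|_u^2=\|P_n^{u'}\|_u^2-\|P_n^u\|_u^2\le\frac{\ell_n(u')-\ell_n(u)}{n+1}.
\]
So \eqref{point} yields
\begin{equation}\label{compare}
\sup_{|\zeta|\ge\rho}|\Pi_n^u-\Pi_n^{u'}|^2\le C\log\frac{\ell_n(u')}{\ell_n(u)} .
\end{equation}

Let $A_n(u)$ be the Gram matrix of the functions $\sqrt{k+1}\,z^k$, $k<n$, so that $\det A_n(u)=\prod_{k<n}\ell_k(u)$. The eigenvalues of $A_n(w)$ have the form $\int w|g_i|^2d\sigma$, with $(g_i)$ orthonormal in $A^2(\D)$ and $\sum|g_i|^2=\sum_{k<n}(k+1)|z|^{2k}$. The function $x\mapsto\log(1+\delta/x)$ is convex. So, as in the Berezin--Lieb inequality,
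\[
\frac1n\log\frac{\det A_n(w+\delta)}{\det A_n(w)}\le\frac1n\sum_{k<n}\int\log\Big(1+\frac\delta w\Big)(k+1)|z|^{2k}d\sigma .
\]
By \eqref{szego}, the right side tends to zero with $\delta$, uniformly in $n$. Also $A_n(w_\delta)\ge\delta$, and hence
\[
\frac1n\log\frac{\det A_n(w+\delta)}{\det A_n(w_\delta)}\le\frac1{n\delta}\operatorname{tr}A_n\big((w-R_\delta)_+\big)\le\delta
\]
if $R_\delta$ is large enough. Applying \eqref{compare} to the pairs $(w,w+\delta)$ and $(w_\delta,w+\delta)$ proves \eqref{cesaro}.

Suppose now that $\lim_n\Pi_n^{w_\delta}$ exists for each $\delta$. By \eqref{cesaro}, these limits converge as $\delta\to0$ to a function $\Pi$, and $\Pi_k^w\to\Pi$ along a set of integers of density one. For each large $n$, choose $k\le n\le k'$ in this set, with $k'/k\to1$. Since $|z|<1$ on $\D$,
\[
\|P_{k'}^w\|_w\le\|P_n^w\|_w\le\|z^{n-k}P_k^w\|_w\le\|P_k^w\|_w .
\]
Hence $\ell_n(w)\to\Pi(\infty)^{-2}$, and
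\[
\|z^{n-k}P_k^w-P_n^w\|_w^2\le\|P_k^w\|_w^2-\|P_n^w\|_w^2=o(1/n).
\]
By \eqref{point}, $\Pi_n^w-\Pi_k^w\to0$. Therefore $\Pi_n^w\to\Pi$. \qed

\end{document}
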